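# On the Hasse principle for Kummer varieties over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Descent replaces a variety by a family of twisted coverings and leaves the task of finding a rational point on one of them. For a Kummer variety, these coverings are torsors under the quadratic twists of an abelian variety. We produce such points over every totally real field, for sufficiently general 2-coverings of products and Weil restrictions of modular elliptic curves, with no hypothesis on Tate–Shafarevich groups. This gives the Hasse principle for a class of K3 surfaces, for Kummer varieties of every dimension, and for a class of rationally connected varieties. The points come from Shimura curves, and they are shown to be nonzero by a trace formula modulo 2.

*2020 Mathematics subject classifications.* 11F80, 11G05, 14G12, 14J28.

## 1. Introduction

### 1.1. Descent and the existence of rational points

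The Brauer–Manin obstruction is expected to explain all failures of the Hasse principle for rationally connected varieties (Colliot-Thélène) and for K3 surfaces (Skorobogatov). Descent transfers this question from a variety to the twists of a torsor over it. In the rationally connected case, Linh [Lin23] established this transfer for connected linear groups, and for all linear groups in the setting of zero-cycles. Demeio [Dem26] did so for finite solvable groups. To apply these theorems, one must be able to find points on the twists, as one can on principal homogeneous spaces of linear groups. We treat a case where the twists are torsors under abelian varieties.

Let $k$ be a totally real number field. Let $F=F_1\times\dots\times F_n$ be a product of totally real finite extensions of $k$, of total degree $r\ge2$. Let $f=(f_i)$ be a binary quartic form over $F$ with invertible discriminant. For $d\in k^\times$, let $C^d$ be the genus one curve $y^2=df$ over $F$, and put $Y^d=\operatorname{Res}_{F/k}C^d$. The *Kummer variety* $X$ of $f$ is a smooth proper model of the quotient of $Y^1$ by $y\mapsto-y$. It has dimension $r$. For $F=k\times k$, it is the K3 surface $z^2=f_1(x_1,1)f_2(x_2,1)$.

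Write $E_i$ for the Jacobian of $y^2=f_i$. For $a\in\operatorname{Hom}_k(F,\bar k)$, let $R_a$ be the set of four roots of $a(f)$. Consider the following conditions.

- **(a)** The image of $\operatorname{Gal}(\bar k/k)$ in the permutations of $\bigsqcup_aR_a$ contains $\prod_a\operatorname{Sym}(R_a)$.
- **(b)** For each $i$, there are an odd place $v_i$ of $k$, unramified in $F$, and a place $w_i$ of $F_i$ of degree one over $v_i$, with the following property. The form $f$ is integral above $v_i$, and its discriminant has valuation $1$ at $w_i$ and $0$ at the other places of $F$ above $v_i$.
- **(c)** Each $E_i$ is modular.

Given (b), condition (c) is automatic unless some $E_i$ has a cyclic isogeny of degree $105$. Indeed, by Tate uniformization at $w_i$, the Galois image in $\operatorname{Aut}(E_i[p])$ has order divisible by $p$. If it is irreducible, it therefore contains $\mathrm{SL}_2(\mathbb F_p)$. For $p\in\{3,5,7\}$, this implies modularity [FLS15, Theorems 3 and 4].

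**Theorem A (Theorem 4.1).** *Assume (a), (b) and (c). If $X$ has a point in every completion of $k$, then $X(k)$ is Zariski dense in $X$.*

In the following application, the side conditions disappear.

**Theorem B (Theorem 4.2).** *Let $G_1,\dots,G_r$ be nonsingular quartic forms over a totally real field $k$, in disjoint sets of at least three variables, with $r\ge 2$. The smooth proper models of the rationally connected variety $z_i^2=G_1G_i$ $(2\le i\le r)$ satisfy the Hasse principle.*

The study of Kummer surfaces through quadratic twists goes back to Skorobogatov and Swinnerton-Dyer [SSD05]. Harpaz and Skorobogatov [HS16] proved the Hasse principle under hypotheses of type (a) and (b), over any number field, assuming the finiteness of Tate–Shafarevich groups. Colliot-Thélène and Skorobogatov [CTS26] recently obtained the first unconditional results, for products of elliptic curves over $\mathbb Q$. They use the Selmer converse announced in [OA26], which concerns elliptic curves over $\mathbb Q$ only. Our proof is independent of [OA26].

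The method has limits. It does not apply to fields with a complex place or to curves with a rational point of order 2. It does not settle the descent conjecture for general finite groups, nor the conjectures recalled above.

### 1.2. Twists of positive rank

The main step is the following statement, which involves no Selmer group.

**Theorem C (Theorem 3.1).** *Let $E$ be a modular elliptic curve of root number $-1$ over a totally real field. Suppose that $E$ is the Jacobian of a binary quartic with Galois group $S_4$ which is integral, with discriminant of valuation $1$, at some odd place. Then $E^d$ has positive rank for every $d$ satisfying suitable local conditions and suitable Chebotarev conditions on its prime factors.*

These conditions leave enough freedom to treat several curves at once and to keep their Selmer groups minimal.

To prove Theorem C, we reduce Heegner points modulo an auxiliary prime. Their reductions are the terms of a weighted trace of Hecke operators on a definite quaternion algebra. One term is nonzero for analytic reasons. After dividing by the largest possible power of a uniformizer above 2, we obtain a nonzero linear form on a Hecke algebra in characteristic 2. The Galois representation over this algebra then locates many more nonzero terms.

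Several ideas have earlier sources.

- The use of coefficients of least 2-adic valuation, together with Galois representations modulo 2, is due to Ono and Skinner [OS98]. Minimal valuations also play a role in [OA26] and [BT26].
- Reduction of Heegner points at an inert prime is a basic tool of [BD05] and [CV05].
- Odd weight functions on ternary lattices appear in [MRT07].
- Dummigan [Dum06] exploited the occurrence of $E[2]$ in its own adjoint representation.
- Our control of Selmer groups follows [MR10] and [HS16].

### 1.3. Notations and conventions

**Fields.** For a number field $K$, we write $\Gamma_K$ for its absolute Galois group and $\chi_d$ for the character of $K(\sqrt d)/K$. A hat denotes the tensor product with the finite adèles. Let $S$ be a finite set of places containing the archimedean and dyadic ones. Then $K_S$ denotes the maximal abelian extension of exponent 2 unramified outside $S$. By class field theory, the kernel of the Artin map to $\operatorname{Gal}(K_S/K)$ is
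$$K^\times\,\mathbb A_K^{\times2}\prod_{v\notin S}\mathcal O_v^\times. \tag{1.1}$$

**Quaternions.** The reduced norm is $\operatorname{Nrd}$. A quaternion is *pure* if its reduced trace is zero.

## 2. Preliminary remarks

### 2.1. Quartics and Selmer groups

Let $f$ be a separable binary quartic over a number field $K$, with Jacobian $E$, and put $V=E[2]$. The roots of $f$ form a $V$-torsor, of class $\xi\in H^1(K,V)$. The group $\Gamma_K$ acts on them through $V\rtimes\mathrm{GL}(V)=S_4$. An element $g$ fixes a root if and only if $\xi(g)\in(g-1)V$. By inflation–restriction, $H^1(S_4,V)$ has order 2.

For $d\in K_w^\times$, let $W_w(d)\subseteq H^1(K_w,V)$ be the Kummer image of $E^d(K_w)$. The curve $y^2=df$ is the 2-covering of $E^d$ of class $\xi$. It therefore has a $K_w$-point if and only if $\xi_w\in W_w(d)$. We use three standard facts.

1. There are quadratic forms on the groups $H^1(K_w,V)$ which refine the local Tate pairings and whose sum vanishes on global classes. Every $W_w(d)$ is maximal isotropic for them. See [PR12, §4] and [KMR13, Lemma 5.2].
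2. Suppose that $w$ is odd, $f$ is integral with discriminant of valuation at most 1, and $d$ is a unit. Then $W_w(d)$ is the group of unramified classes, since the Néron model of $E^d$ has connected special fibre. Inertia acts on the roots trivially (valuation 0) or by a transposition (valuation 1). Hence $\xi_w\in W_w(d)$.
3. Suppose that $w$ is odd and of good reduction. Then $\dim H^1(K_w,V)=2\dim V(K_w)$. If $d$ has odd valuation, $W_w(d)$ contains no nonzero unramified class [MR10, Lemma 2.11].

In the situation of fact 3, if Frobenius is a 3-cycle, then $H^1(K_w,V)=0$. If it is a transposition, then $H^1(K_w,V)$ is a plane with exactly two isotropic lines: the unramified line and another one, which we call the *ramified line*.

**Lemma 2.1.** *Let $\mathrm{Sel}\subseteq H^1(K,V)$ be defined by local conditions $W_w(d_w)$, with $d_w$ a unit for almost all $w$. Let $\mathfrak p$ be an odd good place at which Frobenius is a transposition and the condition is the unramified line. Define $\mathrm{Sel}'$ by using the ramified line at $\mathfrak p$ instead.*

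1. *If $\operatorname{loc}_{\mathfrak p}(\mathrm{Sel})\ne0$, then $\mathrm{Sel}'$ is the kernel of $\operatorname{loc}_{\mathfrak p}$ on $\mathrm{Sel}$.*
2. *Otherwise $\mathrm{Sel}'=\mathrm{Sel}\oplus\langle\eta\rangle$, with $\eta$ ramified at $\mathfrak p$.*

*Proof.* Remove the condition at $\mathfrak p$. By Poitou–Tate duality, the image of the resulting group in $H^1(K_{\mathfrak p},V)$ is a line. It is isotropic by fact 1. It is thus the unramified line in the first case and the ramified line in the second. ∎

### 2.2. Auxiliary places

We return to the setting of Subsection 1.1 and assume (a) and (b). Write $V_i$ and $\xi_i$ for the objects attached to $f_i$. Let $L/k$ be the extension cut out by the action on $\bigsqcup R_a$. Let $\varepsilon_i:\Gamma_k\to\mathbb Z/2$ be the sign of the action on the roots of all conjugates of $f_i$, and put $\varepsilon=(\varepsilon_i)_i$.

Let $S$ be a finite set of places of $k$ containing the archimedean and dyadic ones. We require that outside $S$, the algebra $F$ is unramified and $f$ is integral with unit discriminant.

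A place $p\notin S$ is *neutral* if Frobenius is a 3-cycle at every place of $F$ above $p$. It is an *$i$-place* if it splits completely in $F$, and Frobenius is a transposition at one place $\mathfrak p$ of $F_i$ above $p$ and a 3-cycle at all other places of $F$ above $p$. We call $\mathfrak p$ the *distinguished* place.

**Lemma 2.2.** *Let $d_v\in k_v^\times$ be given for $v\in S$, and let $P$ be a finite set of places outside $S$. Let $\gamma\in\operatorname{Gal}(k_S/k)$ be the Artin symbol of the idèle with components $d_v$ on $S$, uniformizers on $P$, and $1$ elsewhere. Suppose that $\varepsilon(\gamma)=0$. Then there are a neutral place $p_0\notin P$ and an element $d\in k^\times$ such that $d\in d_vk_v^{\times2}$ for $v\in S$, and such that outside $S$ the valuation of $d$ is odd exactly on $P\cup\{p_0\}$.*

*Proof.* Lift $\gamma$ to $g\in\Gamma_k$. Choose $h\in\prod\operatorname{Sym}(R_a)$ such that $hg$ induces a 3-cycle on going once around each of its cycles of blocks. On a cycle of $l$ blocks, $hg$ has cycle type $(3l,l)$, which is even. Hence $\varepsilon(hg)=0$, and so $\varepsilon(h)=0$.

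The kernel of $\varepsilon$ on $\prod\operatorname{Sym}(R_a)$ is generated by $A_4^r$ and by products of two transpositions in conjugate blocks. By (a), it lies in the commutator subgroup of $\operatorname{Gal}(L/k)$. Thus $h$ has a lift acting trivially on $k_S$. Chebotarev's theorem now gives a neutral place with Frobenius $\gamma$ in $k_S$. We conclude by (1.1). ∎

**Lemma 2.3.** *Embed $F_i$ in $\bar k$ by some $a$. Let $\Omega/F_i$ be a finite Galois extension containing $F_i(R_a)$, of 2-power degree over that field. Let $g\in\Gamma_{F_i}$ act as a transposition on $R_a$ and trivially on the other blocks. Then there are infinitely many $i$-places whose distinguished place $\mathfrak p$ has the Frobenius class of $g$ in $\Omega$. If $\eta\in H^1(F_i,V_i)$ has nonzero restriction to $\Omega L$, one may also require $\eta_{\mathfrak p}\ne0$.*

*Proof.* Choose $h\in\operatorname{Gal}(\Omega L/F_i)$ of odd order, trivial on $R_a$ and acting as a 3-cycle on each other block. It is trivial on $\Omega$.

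The restriction of $\eta$ to $\Gamma_{\Omega L}$ is a nonzero equivariant homomorphism to the simple module $V_i$, so it is onto. Hence $hg$ has a lift $\sigma$ with $\eta(\sigma)\notin(\sigma-1)V_i$. Apply Chebotarev's theorem to $\sigma$, keeping only places of degree one over $k$. ∎

Given $(d_v)_{v\in S}$ and a finite set $P$ of $j$-places (for various $j$), define $\mathrm{Sel}_i(P)\subseteq H^1(F_i,V_i)$ by the following conditions: $W_w(d_v)$ above $v\in S$, the ramified line at the distinguished places above $P$, and the unramified condition elsewhere. If $d$ is as in Lemma 2.2, then
$$\mathrm{Sel}_2(E_i^d/F_i)=\mathrm{Sel}_i(P). \tag{2.1}$$
Adding a $j$-place to $P$ does not change $\mathrm{Sel}_i(P)$ for $i\neq j$. Also, $\xi_i$ is locally trivial above $P$.

**Proposition 2.4.** *If $X$ is everywhere locally soluble, there is $d\in k^\times$, a unit at each $v_i$, such that $\mathrm{Sel}_2(E_i^d/F_i)=\langle\xi_i\rangle$ for all $i$.*

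*Proof.* Local points of $X$ are Zariski dense, and a general one lifts to a twist $Y^{d_v}$. Choose such a $d_v$ for each $v\in S$. By fact 2, we may take any unit for $d_{v_i}$. Then $\xi_i\in\mathrm{Sel}_i(P)$ for every $P$.

Suppose that $\eta\in\mathrm{Sel}_i(P)\smallsetminus\langle\xi_i\rangle$. The normal subgroup $\operatorname{Sym}(R_a)$ of $\operatorname{Gal}(L/F_i)$ has no invariants in $V_i$, so $H^1(\operatorname{Gal}(L/F_i),V_i)=\langle\xi_i\rangle$. Thus $\eta$ is nonzero over $L$. By Lemmas 2.3 and 2.1, adding a suitable $i$-place lowers $\dim\mathrm{Sel}_i(P)$. We arrive at a set $P$ with $\mathrm{Sel}_i(P)=\langle\xi_i\rangle$ for all $i$.

Multiplying $d_{v_i}$ by a nonsquare unit changes no local condition. By (b), it changes $\varepsilon_i(\gamma)$ and no other $\varepsilon_j(\gamma)$. We may therefore arrange that $\varepsilon(\gamma)=0$, and apply Lemma 2.2 and (2.1). ∎

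### 2.3. Heegner points and their reduction

Let $E$ be a modular elliptic curve over a totally real field $K$, with a place of multiplicative reduction. Write $a_{\mathfrak p}$ for its Hecke eigenvalues. We use the following known results.

**(H1) Nonvanishing** [FH95, Theorem B]. Prescribe the square class of $d$ at a finite set of places containing the archimedean, dyadic and bad ones. This determines the root number of $E^d$. If it is $+1$, then $L(E^d,1)\ne0$ for some such $d$. If it is $-1$, then $L'(E^d,1)\ne0$ for some such $d$.

**(H2) Rank zero** [Zha01, Theorem A], [Nek12]. If $L(E,1)\ne0$, then $E(K)$ is finite.

**(H3) Parity** [DD11]. The root number of $E$ is $-1$ if and only if its $2^\infty$-Selmer group has odd corank.

**(H4) The Gross–Zagier formula** [YZZ13, Theorem 1.2]. Suppose that $M=K(\sqrt{dD})$ is totally imaginary and that $L(E^d,s)L(E^D,s)$ has a simple zero at $s=1$. Let $S$ be a finite set of finite places outside which $E$ and $\chi_D$ are unramified. Then there exist:

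- a Shimura curve $\mathrm{Sh}_U$ over $K$, whose quaternion algebra is split at the finite places outside $S$, of level $U=U_S\times\prod_{v\notin S}\mathrm{GL}_2(\mathcal O_v)$;
- a morphism $\varphi:\mathrm{Sh}_U\to E$, invariant under the centre, with $\varphi\circ T_{\mathfrak p}=a_{\mathfrak p}\varphi$ for $\mathfrak p\notin S$;
- a point $z$ with complex multiplication by $M$,

such that the point
$$\sum_\sigma\chi_D(\sigma)\,\varphi(z^\sigma) \tag{2.2}$$
has infinite order. The sum is over the $\Gamma_M$-orbit of $z$ modulo the centre.

The level is maximal outside $S$ because we allow $z$ to have any conductor, and an unramified representation is spanned by the translates of its spherical vector. We may shrink $U_S$. We always take it small enough that $\chi_D\circ\operatorname{Nrd}$ is trivial on $U$, and that $U_v$ modulo the centre is torsion-free for some $v\in S$.

Any point of the form (2.2) is defined over $K(\sqrt d,\sqrt D)$. A nonzero multiple of it lies in the sum of the images of $E^d(K)$ and $E^D(K)$.

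**(H5) Supersingular reduction** [Car86a, §11], [CV05, §3]. Let $q\notin S$, and fix a place of $\bar K$ above $q$. The curve $\mathrm{Sh}_U$ has good reduction at $q$. Let $B$ be the totally definite quaternion algebra that is ramified at $q$ and agrees with the algebra of $\mathrm{Sh}_U$ at the other finite places. Let $\Pi$ be a uniformizer of $B_q$, and put
$$U'=U^q\,\mathcal O_{B_q}^\times,\qquad\mathscr S=\widehat B^\times/\widehat K^\times U'.$$
Modulo the centre, the supersingular points are identified with $B^\times\backslash\mathscr S$. The identification respects the $T_{\mathfrak p}$ for $\mathfrak p\ne q$, and Frobenius acts by right multiplication by $\Pi$.

Let $M$ be a totally imaginary quadratic extension in which $q$ is inert. Modulo the centre, a $\Gamma_M$-orbit of CM points of conductor prime to $q$ is identified with a set
$$M^\times\backslash\widehat M^\times xU'/\widehat K^\times U'\qquad(M\subset B,\ x\in\widehat B^\times). \tag{2.3}$$
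Here $\Gamma_M$ acts through the reciprocity map, and reduction is the natural map to $B^\times\backslash\mathscr S$. Every set (2.3) arises in this way.

By our choice of level, $B^\times/K^\times$ acts freely on $\mathscr S$.

## 3. Twists of positive rank

**Theorem 3.1 (Theorem C).** *Let $K$ be totally real, and let $f$ be a binary quartic over $K$ with Galois group $S_4$. Suppose that its Jacobian $E$ is modular with root number $-1$, and that $f$ is integral with discriminant of valuation $1$ at an odd place $w$. Let $N\subseteq\Gamma_K$ be the closed normal subgroup generated by inertia at $w$. Then there exist:*

- *a finite set $\Sigma$ of finite places;*
- *a finite Galois extension $\Omega/K$, unramified at the finite places outside $\Sigma$, which contains the splitting field of $f$ and has 2-power degree over it;*
- *an even integer $m\ge0$ and elements $g_1,\dots,g_m\in N$ acting on the roots as transpositions,*

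*with the following property. Let $d\in K^\times$ be totally positive and a square at every place of $\Sigma$. Suppose that the places where $d$ has odd valuation consist of distinct places $\mathfrak p_1,\dots,\mathfrak p_m$, with the Frobenius classes of $g_1,\dots,g_m$ in $\Omega$, and of any number of places where Frobenius is a 3-cycle. Then $E^d(K)$ is infinite.*

The rest of this section contains the proof.

### 3.1. A nonzero period

Changing a unit square class at $w$ exchanges split and nonsplit reduction, and so changes the root number. By (H1), there is thus a totally negative $D$ with $L(E^D,1)\ne0$ which is a unit at $w$. We may also require $D$ to have odd valuation at some odd place $\mathfrak s$ where $f$ is integral with unit discriminant. By (H2), $E^D(K)$ is finite.

Let $S$ be a finite set of finite places which generates the class group. We require it to contain the dyadic places, those where $\chi_D$ ramifies, and those where $f$ is not integral with unit discriminant.

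By (H1), there is a totally positive $d_1$, a square at each place of $S$, with $L'(E^{d_1},1)\ne0$. Apply (H4) to $M_0=K(\sqrt{d_1D})$, and let $y$ be the resulting point of infinite order. Since $E^D(K)$ is finite, we may multiply $\varphi$ by an integer and assume that $y\in E(K(\sqrt{d_1}))$.

**Lemma 3.2.** *There are infinitely many places $q$ such that $d_1$ is a square and $D$ is not a square at $q$, Frobenius at $q$ is a 4-cycle, and the reduction $\bar y\in E(\mathbb F_q)$ at a place above $q$ has order divisible by $2^{|S|+3}$.*

*Proof.* Write $\mathbf T$ for the 2-adic Tate module of $E$. Let $\tau$ generate the tame inertia at $w$. It acts on the roots as a transposition, and on $\mathbf T$ as a transvection that is nontrivial modulo 2. Choose a conjugate $\tau'$ whose reduction modulo 2 differs from that of $\tau$. In the basis of their fixed vectors, $\tau$ and $\tau'$ are elementary matrices with unit entries. They therefore generate $\mathrm{SL}_2(\mathbb Z_2)$ topologically, and this group is the image of $N$.

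Let $N_0$ be the kernel of $N$ on $\mathbf T$. The image of $N$ in $S_4$ is the whole group, which is not generated by two transpositions. Hence $N_0$ acts nontrivially on the roots, and its image is the normal Klein subgroup. So some $\sigma_0\in\tau N_0$ is a 4-cycle.

Let $N_1$ be the kernel of $N_0$ on the roots, and let $c:\Gamma_{K(\sqrt{d_1})}\to\mathbf T$ be a Kummer cocycle of $y$. Its class is not torsion. The group $N$ fixes $\sqrt{d_1}$, and restriction to $N$ is injective on cohomology because $\mathbf T^N=0$. Further restriction to $N_1$ has torsion kernel, because $-1\in N/N_0$ and $N_0/N_1$ is finite. Thus $c(N_1)$ is a nonzero $\mathrm{SL}_2(\mathbb Z_2)$-submodule of $\mathbf T$, hence open. After multiplying $\sigma_0$ by an element of $N_1$, we may assume that $c(\sigma_0)\neq0$ in $\mathbf T/(\tau-1)\mathbf T\cong\mathbb Z_2$.

Multiply $\sigma_0$ by an inertia element at $\mathfrak s$ that moves $\sqrt D$. This does not change its action on $\sqrt{d_1}$, on the roots, or on the 2-power division points of $y$. The image of $\bar y$ in $E(\mathbb F_q)\otimes\mathbb Z_2=\mathbf T/(\mathrm{Frob}_q-1)\mathbf T$ is $c(\mathrm{Frob}_q)$. So every $q$ whose Frobenius is close enough to this product has the required properties. ∎

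Fix such a $q\notin S$, prime to $d_1$, to $D$ and to the conductor of $z$. We use the notation of (H5). The morphism $\varphi$ extends over $q$ by the Néron property. This gives a function
$$\psi:B^\times\backslash\mathscr S\to E(\bar{\mathbb F}_q),\qquad\psi(x)=\chi_D(\operatorname{Nrd}x)\,\varphi(x).$$
It satisfies
$$T_{\mathfrak p}\psi=\chi_D(\mathfrak p)a_{\mathfrak p}\psi\quad(\mathfrak p\notin S\cup\{q\}),\qquad\psi(x\Pi)=-\mathrm{Frob}_q\,\psi(x). \tag{3.1}$$
The sum of $\psi$ over any set (2.3) is, up to sign, the reduction of a point (2.2). In particular, for some $M_0\subset B$ and some $x_0$, this sum is $\pm\bar y$. Write $M_0=K(b_0)$, with $b_0$ pure of norm $\nu_0=-d_1D$.

For a finite place $v$, let $\mathcal Q_v$ be the set of pure quaternions of norm $\nu_0$ in $B_v$. By the Skolem–Noether theorem, $x\mapsto x^{-1}b_0x$ identifies $M_{0,v}^\times\backslash B_v^\times$ with $\mathcal Q_v$.

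For $v\notin S\cup\{q\}$, the *content* of a matrix over $K_v$ is the fractional ideal generated by its entries. Since $v$ is odd, a pure matrix of unit content is not scalar modulo $v$, so it is $\mathrm{GL}_2(\mathcal O_v)$-conjugate to a companion matrix. Thus **the norm and the content of a pure matrix determine its $\mathrm{GL}_2(\mathcal O_v)$-conjugacy class**. Given $\Sigma\supseteq S\cup\{q\}$ and $b\in\widehat B^\times$, we write $\mathfrak c(b)$ for the product of the contents of $b$ outside $\Sigma$.

**Lemma 3.3.** *There exist:*

- *a finite set $\Sigma\supseteq S\cup\{q\}$ of finite places at which $d_1$ is a square;*
- *a character $\omega$ of $\widehat K^\times/K^\times$ of 2-power order, unramified outside $\Sigma$, with $\omega_q(-1)=-1$;*
- *compactly supported $U'_v$-invariant functions $\alpha_v:\mathcal Q_v\to\mathbb Z$ for $v\in\Sigma$, with $\alpha_v(-b)=\omega_v(-1)\alpha_v(b)$;*
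- *an ideal $\mathfrak c_0$,*

*such that, for $\alpha=\prod_{v\in\Sigma}\alpha_v$, the element*
$$\sum_{\substack{x\in M_0^\times\backslash\mathscr S\\ \mathfrak c(x^{-1}b_0x)=\mathfrak c_0}}\alpha(x^{-1}b_0x)\,\psi(x) \tag{3.2}$$
*has nonzero 2-primary component.*

*Proof.* First take $\Sigma=S\cup\{q\}$ and $\mathfrak c_0=\mathfrak c(x_0^{-1}b_0x_0)$. Let $\delta_v$ be the characteristic function of the $U'_v$-orbit of $x_0^{-1}b_0x_0$, and put $\delta_v^\pm(b)=\delta_v(b)\pm\delta_v(-b)$.

For $\alpha=\prod\delta_v$, the sum (3.2) is $\pm\bar y$. The set $\mathcal Q_q$ has two $U'_q$-orbits, distinguished by reduction modulo $\Pi$. They are exchanged both by $b\mapsto-b$ and by conjugation by $\Pi$. By (3.1), replacing $\delta_q$ by $\delta_q^-$ therefore gives $\pm2\bar y$. Hence the sums (3.2) attached to the functions
$$\delta_q^-\prod_{v\in S}\delta_v^{e_v},\qquad(e_v)\in\{\pm1\}^S,$$
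add up to $\pm2^{|S|+1}\bar y$.

Let $j\in B^\times$ anticommute with $b_0$. If $\alpha(-b)=-\alpha(b)$, the substitution $x\mapsto jx$ shows that (3.2) is killed by 2. By Lemma 3.2, some choice with $\prod_Se_v=-1$ thus gives a sum with nonzero 2-primary component. Fix this choice, and put $e_q=-1$.

For $v\in S\cup\{q\}$, choose a character $\omega_v$ of $\mathcal O_v^\times$ of 2-power order with $\omega_v(-1)=e_v$. Their product induces a character $\omega_0$ of the free group $\mathcal O_K^\times/\{\pm1\}$. Write $\omega_0=\zeta_{2^l}^{\beta}$, with $\beta\in\operatorname{Hom}(\mathcal O_K^\times,\mathbb Z_2)$.

By Kummer theory, for large $e$, the homomorphism $2^e\beta$ is induced by an element of $\Gamma_K$ fixing $\mu_{2^\infty}$ and $\sqrt{d_1}$. So there are infinitely many places $\mathfrak r$ at which $d_1$ is a square and whose $2^{l+e}$-th power residue symbol restricts to $\omega_0$ on $\mathcal O_K^\times$. Choose one outside $S\cup\{q\}$ and prime to $\nu_0$ and $\mathfrak c_0$. Let $\omega_{\mathfrak r}$ be the inverse of that symbol, so that $\omega_{\mathfrak r}(-1)=1$.

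The product of all the $\omega_v$ is now trivial on $\mathcal O_K^\times$. It therefore extends to a character $\omega$ as required. Finally, add $\mathfrak r$ to $\Sigma$, and let $\alpha_{\mathfrak r}$ be the characteristic function of the integral matrices. This does not change (3.2). ∎

Choose a homomorphism $E(\bar{\mathbb F}_q)\to\mathbb Q_2/\mathbb Z_2$ that does not kill (3.2). Write its composite with $\psi$ as $2^{-\kappa}h \bmod\mathbb Z_2$, where $h:B^\times\backslash\mathscr S\to\mathbb Z_2$. Then
$$T_{\mathfrak p}h\equiv\pm a_{\mathfrak p}h\pmod{2^\kappa}\qquad(\mathfrak p\notin\Sigma). \tag{3.3}$$

### 3.2. The trace formula modulo 2

Let $\mathcal O=\mathbb Z_2[\omega]$, with uniformizer $\varpi$ and residue field $\mathbb F_2$. For $v\in\Sigma$, extend $\alpha_v$ to all pure quaternions by
$$\alpha_v(cb)=\omega_v(c)^{-1}\alpha_v(b)\qquad(c\in K_v^\times,\ b\in\mathcal Q_v),$$
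and by zero elsewhere. This is consistent by Lemma 3.3. For $t\in K_v$ and $b$ pure, put
$$\Phi_v(t+b)=\begin{cases}\alpha_v(b)&\text{if }|t|_v^2<|\operatorname{Nrd}b|_v,\\0&\text{otherwise.}\end{cases}$$
The function $\Phi_v$ is locally constant on $B_v^\times$ and compactly supported modulo the centre.

The function $\Phi_q$ is bi-invariant under $1+\Pi\mathcal O_{B_q}$. Indeed, up to scalars, it is supported on the units whose reduction modulo $\Pi$ has trace zero. On these it depends only on the reduction, since $\omega_q$ is tame. Choose an open subgroup $U''\subseteq U'$, equal to $U'$ outside $\Sigma$ and to $1+\Pi\mathcal O_{B_q}$ at $q$, under which all the $\Phi_v$ are bi-invariant.

Let $\mathcal A$ be the space of $\bar{\mathbb Q}_2$-valued functions on $B^\times\backslash\widehat B^\times/U''$ with central character $\omega$. Let $\mathcal H=\mathcal O[T_{\mathfrak p}:\mathfrak p\notin\Sigma]$ be the spherical Hecke algebra outside $\Sigma$. We view its elements as bi-invariant functions on which the centre acts by $\omega^{-1}$. Let $\mathbb T$ be the image of $\mathcal H$ in $\operatorname{End}\mathcal A$.

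Call $d\in K^\times$ *admissible* if it is totally positive and a square at each place of $\Sigma$. An admissible $d$ is determined modulo squares by the set of places where its valuation is odd. Indeed, the ratio of two such elements defines an everywhere unramified extension split at $S$, and $S$ generates the class group.

**Proposition 3.4.** *There is a nonzero $\mathcal O$-linear form $\lambda:\mathbb T\to\mathbb F_2$ with the following properties.*

1. *For $\mathfrak p\notin\Sigma$ and $T\in\mathbb T$, one has $\lambda(T_{\mathfrak p}^2T)=a_{\mathfrak p}\lambda(T)$.*
2. *Let $P$ be a finite set of finite places outside $\Sigma$ with $\lambda(\prod_{\mathfrak p\in P}T_{\mathfrak p})\ne0$. Then some admissible $d$ has odd valuation exactly on $P$, and $E^d(K)$ is infinite.*

*Proof.* For $T\in\mathcal H$, put $\Phi_T=T\prod_{v\in\Sigma}\Phi_v$ and
$$\Lambda(T)=\sum_{x\in B^\times\backslash\mathscr S}h(x)\sum_{\gamma\in B^\times/K^\times}\Phi_T(x^{-1}\gamma x)\ \in\mathcal O.$$
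The sums are finite because $B$ is totally definite.

*The spectral side.* The function $\sum_\gamma\Phi_T(x^{-1}\gamma x')$ is the kernel of convolution by $\Phi_T$ on $\mathcal A$. Thus, up to the index $[\widehat K^\times U':\widehat K^\times U'']$, the number $\Lambda(T)$ is the trace of this convolution followed by multiplication by $h$. The convolution is the composite of $T$ with a fixed operator. Hence $\Lambda$ factors through $\mathbb T$.

*The geometric side.* A contributing $\gamma$ has the form $t+b$, where $t\in K$ and $b\neq0$ is pure. The norm of $b$ has the form $-dD$ with $d$ admissible. For each square class of norms that occurs, choose a pure $b_\nu\in B$, of norm $\nu$. We take $b_{\nu_0}=b_0$.

The lines $Kb$ in this class form one conjugacy class. The stabilizer of $Kb_\nu$ is
$$G_\nu=K(b_\nu)^\times\sqcup j_\nu K(b_\nu)^\times,$$
where $j_\nu$ anticommutes with $b_\nu$. Since $\alpha$ is even, we can define
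$$I(\nu,\mathfrak c)=\sum_{\substack{x\in G_\nu\backslash\mathscr S\\ \mathfrak c(x^{-1}b_\nu x)=\mathfrak c}}h(x)\,\alpha(x^{-1}b_\nu x).$$
The sum is finite, by the finiteness of class numbers.

Outside $\Sigma$, the matrix $t+x^{-1}b_\nu x$ has content $(t)+\mathfrak c$ and determinant $t^2+\nu$. These determine its elementary divisors. So the value of $T$ on it is a number $T[t,\nu,\mathfrak c]$, which is **unchanged when $t$ is replaced by $-t$**. Since $B^\times/K^\times$ acts freely on $\mathscr S$, we obtain
$$\Lambda(T)=\sum_{\nu,\mathfrak c}I(\nu,\mathfrak c)\sum_tT[t,\nu,\mathfrak c].$$
Here $t$ runs through the elements of $K$ with $|t|_v^2<|\nu|_v$ for all $v\in\Sigma$.

Let $\varpi^\mu$ generate the ideal spanned by all the $I(\nu,\mathfrak c)$. By Lemma 3.3, $2I(\nu_0,\mathfrak c_0)\notin2^\kappa\mathcal O$. Hence $\varpi^{\mu+1}$ divides $2^\kappa$. Define
$$\lambda(T)=\varpi^{-\mu}\Lambda(T)\bmod\varpi.$$
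The terms for $t$ and $-t$ cancel in pairs, leaving
$$\lambda(T)=\sum_{\nu,\mathfrak c}T[0,\nu,\mathfrak c]\;\varpi^{-\mu}I(\nu,\mathfrak c)\bmod\varpi. \tag{3.4}$$

Modulo the centre, the double coset of a matrix of norm $\nu$ and content $\mathfrak c$ is given by the integral ideal $\nu\mathfrak c^{-2}$, taken outside $\Sigma$. This ideal determines the admissible class $-\nu/D$, and hence the pair $(\nu,\mathfrak c)$. So if $T$ is supported on a single double coset, (3.4) has at most one term. By the definition of $\mu$, it follows that $\lambda\ne0$.

*Proof of 2.* The function $\prod_PT_{\mathfrak p}$ is supported on the double coset of $\prod_P\mathfrak p$. Thus $\prod_P\mathfrak p=\nu\mathfrak c^{-2}$ for a pair with $I(\nu,\mathfrak c)\notin2^\kappa\mathcal O$. The admissible element $d=-\nu/D$ has odd valuation exactly on $P$.

The place $q$ is inert in $M=K(b_\nu)=K(\sqrt{dD})$, so $\operatorname{Nrd}j_\nu$ has odd valuation at $q$. We can therefore compute $I(\nu,\mathfrak c)$ by summing over those $x\in M^\times\backslash\mathscr S$ for which $\operatorname{Nrd}x_q$ has even valuation. This expresses $I(\nu,\mathfrak c)$ as an $\mathcal O$-linear combination of sums of $h$ over sets (2.3). One of these sums is nonzero modulo $2^\kappa$.

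By (H5), some point (2.2) attached to $M$ then has a reduction of even order. The curve $E$ has no point of order 2 over $K(\sqrt d,\sqrt D)$, so this point has infinite order. Since $E^D(K)$ is finite, $E^d(K)$ is infinite.

*Proof of 1.* Modulo $\varpi$, the algebra $\mathcal H$ is the Hecke algebra of $\mathrm{PGL}_2$. Let $\beta$ and $\beta'$ run through representatives of the neighbours of the base vertex in the tree at $\mathfrak p$. For $b$ pure and invertible,
$$(T_{\mathfrak p}TT_{\mathfrak p})(b)\equiv\sum_{\beta,\beta'}T(\beta^{-1}b\beta')\equiv\sum_\beta T(\beta^{-1}b\beta)\pmod\varpi.$$
Indeed, $T$ is invariant under inversion modulo $\varpi$, and $b$ is an involution in $\mathrm{PGL}_2$. So the terms $(\beta,\beta')$ and $(\beta',\beta)$ agree.

Both ends of this congruence depend only on the norm and the content of $b$. We may thus substitute it into (3.4). Moving the sum over neighbours onto $h$ gives
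$$\Lambda(T_{\mathfrak p}^2T)\equiv\sum_\nu\sum_{x\in G_\nu\backslash\mathscr S}(T_{\mathfrak p}h)(x)\,\alpha(x^{-1}b_\nu x)\,T(x^{-1}b_\nu x)\pmod{\varpi^{\mu+1}}.$$
We conclude by (3.3) and (3.4). ∎

### 3.3. The Galois representation

Let $A$ be the quotient of $\mathbb T$ by the ideal $\{T:\lambda(T\mathbb T)=0\}$. It is a nonzero finite $\mathbb F_2$-algebra. It is generated by the elements $T_{\mathfrak p}-a_{\mathfrak p}$, which have square zero by Proposition 3.4. Hence $A$ is local with residue field $\mathbb F_2$, and every element of its maximal ideal $\mathfrak m$ has square zero.

**Lemma 3.5.** *There is a representation $\rho:\Gamma_K\to\mathrm{SL}_2(A)$ lifting $V=E[2]$ and unramified at the finite places outside $\Sigma$, such that $\operatorname{tr}\rho(\mathrm{Frob}_{\mathfrak p})=T_{\mathfrak p}$ for $\mathfrak p\notin\Sigma$. Moreover, $\operatorname{tr}\rho(\phi)=0$ for some $\phi$ acting on the roots as a 4-cycle.*

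*Proof.* Let $\pi$ be an automorphic representation contributing to $\mathcal A$. Since $\omega_q(-1)=-1$, its component $\pi_q$ is not a character of the reduced norm. In $B_q^\times/(1+\Pi\mathcal O_{B_q})$, the elements of even valuation form an abelian subgroup of index 2. So $\pi_q$ is induced from this subgroup, and is isomorphic to its unramified quadratic twist.

By the Jacquet–Langlands correspondence, $\pi$ gives a cuspidal Hilbert eigenform of parallel weight 2 that is supercuspidal at $q$. By [Car86b, Théorème A], this form has a 2-adic Galois representation compatible with the local Langlands correspondence at all odd places. In particular, a Frobenius lift $\phi$ at $q$ has trace zero. It is a 4-cycle by Lemma 3.2.

For the eigenforms of the localization of $\mathbb T$ at $\mathfrak m$, the residual representation is $V$, which is absolutely irreducible. By [Car94, Théorème 2], their Galois representations descend to this localization. Let $\rho$ be the resulting representation over $A$. Its determinant comes from $\mathcal O^\times$, so it is trivial. ∎

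Write $K'$ for the maximal abelian extension of $K$ of exponent 2 that is unramified outside $\Sigma$ and the archimedean places. Call $g\in\Gamma_K$ *even* or *odd* according to its action on the roots. Let $J\subseteq A$ be the ideal generated by the $\operatorname{tr}\rho(g)$, where $g\in N$ acts on the roots as a transposition.

**Proposition 3.6.** *There is a homomorphism $\theta$ from the group of even elements of $\Gamma_K$ to $(A/J)^\times$, trivial on $\Gamma_{K'}$, such that in $A/J$,*
$$\operatorname{tr}\rho(g)=\begin{cases}\theta(g)&\text{if $g$ acts on the roots as a 3-cycle,}\\0&\text{otherwise.}\end{cases}$$

*Proof.* Choose $s\in\Gamma_K$ with $\rho(s)$ of order 3. There is a $\mathbb Z/2$-grading $\mathrm M_2(A)=\mathcal C^+\oplus\mathcal C^-$, where
$$\mathcal C^+=A[\rho(s)]\cong A\otimes\mathbb F_4,\qquad\mathcal C^-=\{x:x\rho(s)=\rho(s)^{-1}x\}.$$
Over $A\otimes\mathbb F_4$, these become the diagonal and the antidiagonal matrices. Modulo $\mathfrak m$, the matrix $\rho(g)$ is homogeneous of the same parity as $g$. Let $J'\subseteq\mathfrak m$ be generated by the coordinates of the components of the opposite parity, for all $g$. Since the trace vanishes on $\mathcal C^-$, we have $J\subseteq J'$.

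We claim that $J=J'$. Otherwise, pass to a quotient of $A$ in which $J=0$ and $J'=\{0,\epsilon\}$, with $\epsilon\neq0$ and $\epsilon\mathfrak m=0$. There we can write uniquely
$$\rho(g)=(1+\epsilon\eta(g))\,\rho_0(g),$$
with $\rho_0(g)$ homogeneous and $\eta(g)\in\mathcal C^-/\mathfrak m\mathcal C^-$. Under conjugation, this last module is isomorphic to $V$. Comparing homogeneous components shows that $\eta$ is a cocycle with values in $V$. It is nonzero and vanishes at $s$. Since $V^s=0$, it is not a coboundary.

For $g$ odd, $\operatorname{tr}\rho(g)=\epsilon\operatorname{tr}(\eta(g)\bar\rho(g))$. The form $x\mapsto\operatorname{tr}(x\bar\rho(g))$ on $V$ is nonzero and $g$-invariant. Hence
$$\operatorname{tr}\rho(g)=0\iff\eta(g)\in(g-1)V. \tag{3.5}$$

Let $g\in N$ be a transposition, and let $g'\in N$ fix all the roots. Applying (3.5) to $g$ and $g'g$ gives $\eta(g')\in(g-1)V$. As $g$ varies, these lines have zero intersection, so $\eta(g')=0$. Thus $\eta|_N$ comes from $H^1(S_4,V)=\langle\xi\rangle$. Restriction to $N$ is injective because $V^N=0$, so the class of $\eta$ is $\xi$.

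The 4-cycle $\phi$ fixes no root, so $\eta(\phi)\notin(\phi-1)V$. This contradicts (3.5) and Lemma 3.5, and proves the claim.

We now work modulo $J$. If $g$ is odd, then $\rho(g)\in\mathcal C^-$ has trace 0 and determinant 1, so $\rho(g)^2=1$. If $g$ is even, write
$$\rho(g)=\zeta(g)\theta(g),\qquad\zeta(g)\in\mathbb F_4^\times,\quad\theta(g)\in1+\mathfrak m\mathcal C^+.$$
The element $\theta(g)$ has square 1, and its norm to $A/J$ is 1. It thus equals its conjugate, and so lies in $A/J$. This gives the formula for the trace. Finally, $\theta$ is unramified outside $\Sigma$ and kills the square of every element of $\Gamma_K$. It is therefore trivial on $\Gamma_{K'}$. ∎

### 3.4. End of proof of Theorem 3.1

The generators of $J$ lie in the nilpotent ideal $\mathfrak m$. Choose transpositions $g_1,\dots,g_m\in N$, with $m\geq0$ maximal, such that
$$u=\prod_{j=1}^m\operatorname{tr}\rho(g_j)\ne0.$$
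Then $uJ=0$. By the definition of $A$, the linear form $x\mapsto\lambda(ux)$ on $A/J$ is nonzero. By Proposition 3.6, the values of $\theta$ span $A/J$. Hence $\lambda(u\theta(g_0))\ne0$ for some even $g_0$. Multiplying by $s^2$ if necessary, we may assume that $g_0$ is a 3-cycle.

Let $\Omega$ be the compositum of $K'$, the splitting field of $f$, and the field cut out by $\rho$. Choose distinct places $\mathfrak l_0,\dots,\mathfrak l_m\notin\Sigma$ with the Frobenius classes of $g_0,\dots,g_m$ in $\Omega$. Then $\lambda(\prod T_{\mathfrak l_j})\ne0$. By Proposition 3.4 and (1.1),
$$g_0g_1\cdots g_m=1\quad\text{in }\operatorname{Gal}(K'/K). \tag{3.6}$$
The sign character factors through this group, so $m$ is even.

Let $d$ be as in the theorem, and let $P$ be the set of places where its valuation is odd. By (1.1), the product of the Frobenius elements at $P$ is trivial in $\operatorname{Gal}(K'/K)$. By (3.6), the product over the 3-cycle places of $P$ is therefore $g_0$. Proposition 3.6 gives
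$$\lambda\Big(\prod_{\mathfrak p\in P}T_{\mathfrak p}\Big)=\lambda(u\,\theta(g_0))\ne0.$$
By Proposition 3.4 and the uniqueness of admissible classes, $E^d(K)$ is infinite. ∎

## 4. The Hasse principle

### 4.1. Kummer varieties

**Theorem 4.1 (Theorem A).** *Assume (a), (b) and (c), and suppose that $X$ is everywhere locally soluble. Then $Y^d(k)$ is Zariski dense in $Y^d$ for some $d\in k^\times$. In particular, $X(k)$ is Zariski dense in $X$.*

*Proof.* Multiply $f$ by the element given by Proposition 2.4. This preserves $X$ and the hypotheses, so we may assume that $\mathrm{Sel}_2(E_i/F_i)=\langle\xi_i\rangle$ for all $i$. Since $E_i(F_i)[2]=0$, the Cassels–Tate pairing shows that the $2^\infty$-Selmer group has corank 1. By (H3), $E_i$ has root number $-1$.

Theorem 3.1, applied to $(F_i,f_i,w_i)$, provides $\Sigma_i$, $\Omega_i$ and $g_{i,1},\dots,g_{i,m_i}$, with $m_i$ even. By (b), inertia at $w_i$ acts trivially on all blocks $R_a$ except that of the chosen embedding of $F_i$. The same is then true of the $g_{i,j}$, so Lemma 2.3 applies to them. Enlarge $S$ to contain the places below the $\Sigma_i$, and take $d_v=1$ for $v\in S$.

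Starting from $P=\varnothing$, we add $i$-places two at a time, keeping $\mathrm{Sel}_i(P)=\langle\xi_i\rangle$.

- First add one whose distinguished place $\mathfrak p$ has the class of $g_{i,2j-1}$. By Lemma 2.1, the Selmer group becomes $\langle\xi_i,\eta\rangle$, with $\eta$ ramified at $\mathfrak p$.
- The extension $\Omega_iL$ is unramified at $\mathfrak p$, so $\eta$ is nonzero over it. By Lemma 2.3, we can add an $i$-place whose distinguished place $\mathfrak p'$ has the class of $g_{i,2j}$ and satisfies $\eta_{\mathfrak p'}\ne0$. By Lemma 2.1, the Selmer group is again $\langle\xi_i\rangle$.

Do this for all $i$ and all $j\le m_i/2$. The resulting set $P$ contains an even number of $i$-places for each $i$. Hence $\varepsilon(\gamma)=0$, and Lemma 2.2 gives an element $d\in k^\times$.

In each $F_i$, this element satisfies the conditions of Theorem 3.1. So $E_i^d(F_i)$ is infinite. By (2.1), the nonzero group $E_i^d(F_i)/2$ embeds in $\langle\xi_i\rangle$. Thus $\xi_i$ is the class of a rational point, and the curve $y^2=df_i$ is isomorphic to $E_i^d$ over $F_i$. It follows that
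$$Y^d\cong\prod_i\operatorname{Res}_{F_i/k}E_i^d.$$
Each factor is simple over $k$, because its 2-torsion is a simple Galois module by (a). Each factor has infinitely many rational points, so these are Zariski dense in it. Finally, $Y^d$ has a dominant rational map to $X$. ∎

### 4.2. Rationally connected varieties

The variety in Theorem B is the quotient of the product of the double covers $y_i^2=G_i$ of projective spaces by the diagonal involution. These double covers are Fano, so the quotient is rationally connected.

**Theorem 4.2 (Theorem B).** *If a smooth proper model $Z$ of this variety is everywhere locally soluble, then $Z(k)$ is Zariski dense.*

*Proof.* Consider the affine space of tuples of vectors $(u_i,u_i')_{1\le i\le r}$, and put
$$f_i(x,x')=G_i(xu_i+x'u_i').$$
Let $\mathcal Z$ be the locus where some $f_i$ is a constant multiple of a square. It has codimension at least 2. Indeed, the lines tangent to $G_i=0$ form an irreducible hypersurface in the Grassmannian, whose general member is simply tangent.

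Choose a finite set $S$ of places such that, for $v\notin S$, every integral tuple whose reduction avoids $\mathcal Z$ gives curves $y^2=f_i$ with $k_v$-points. This is possible by the Weil bounds and Hensel's lemma. We impose three kinds of conditions on integral tuples.

- For $v\in S$, the values $G_i(u_i)$ are nonzero and lie in one square class of $k_v$. This is an open condition, stable under scaling, and it is nonempty because $Z(k_v)\ne\varnothing$.
- For $v\notin S$, the reduction avoids $\mathcal Z$.
- At $r$ distinct large places $v_i\notin S$, condition (b) holds. This is a nonempty congruence condition, since the discriminant vanishes to first order at a simply tangent line.

By Ekedahl's sieve [BBL16, §3], these tuples have positive density.

The generic line section of each $G_i$ has Galois group $S_4$. So (a) holds outside a thin set, which has density zero. The $j$-invariants of the $f_i$ are nonconstant, and $X_0(105)(k)$ is finite by Faltings' theorem. So, given (b), condition (c) holds outside a proper closed subset.

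We obtain a Zariski dense set of tuples whose Kummer varieties are everywhere locally soluble and satisfy (a), (b) and (c), with $F=k^r$. For a general tuple, the Kummer variety is birational to the preimage in $Z$ of the corresponding product of lines. We conclude by Theorem 4.1. ∎
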